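\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\gradx}{\nabla_x}
\newcommand{\divx}{\operatorname{div}_x}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\tg}{\widetilde{\gamma}}
\newcommand{\tP}{\widetilde{\Psi}}
\newcommand{\bP}{\overline{\Psi}}
\newcommand{\dd}{\,\mathrm{d}}

\title[The Kato estimate and the Dirichlet problem]{The Kato square root estimate implies\\ solvability of the Dirichlet problem}
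\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study parabolic and elliptic equations in divergence form in the half-space over an arbitrary measure space with a gradient. The coefficients are real, measurable, not necessarily symmetric, and independent of the transversal variable. We prove that the Kato square root estimate for the tangential part of the operator implies, by itself, solvability of the $L^p$ Dirichlet problem for large $p$. No doubling, Poincar\'e or Harnack inequality is assumed, and the range of $p$ depends only on ellipticity and the Kato constant. This solves the Dirichlet problem for $A_2$-weighted parabolic operators with measurable time dependence. If the tangential block is symmetric and time-independent, it gives an unconditional and dimension-free theorem over every base space.
\end{abstract}

\maketitle

\section{Introduction and main result}

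Let $(X,m)$ be a measure space carrying a gradient $\gradx$, that is, a closed operator that obeys the chain rule (Section~\ref{base}). Put $Z\coloneqq X\times\R$ and $\mathrm d\mu\coloneqq \mathrm dm\dd t$. This paper concerns the Dirichlet problem in the half-space $(0,\infty)\times Z$ for
\begin{equation}\label{op}
\cL u\coloneqq\partial_tu-\operatorname{div}_{\lambda,x}\big(A(x,t)\nabla_{\lambda,x}u\big)=0,
\qquad A=\begin{pmatrix}a&b^\top\\ c&B\end{pmatrix}.
\end{equation}
The divergence is taken with respect to $m$. The matrix $A$ is real, measurable, bounded and elliptic with constant $\kappa$, and it does not depend on the transversal variable $\lambda$. The block $B$ defines the tangential operator
\[
\cH\coloneqq\partial_t-\divx(B\gradx),
\]
which is maximal accretive in $L^2(\mu)$. We say that \emph{the Kato estimate holds with constant $K$} if
\begin{equation}\label{kato}
\|\gradx v\|_2\le K\|\sqrt{\cH}\,v\|_2,\qquad \|\gradx v\|_2\le K\|\sqrt{\cH^*}\,v\|_2
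\end{equation}
on the domains of $\cH$ and $\cH^*$, respectively.

Our aim is to show that \eqref{kato} is all that is needed to solve the Dirichlet problem. In the statement, $\cD$ is a class of boundary data that is dense in $L^p(\mu)$. It is defined in Section~\ref{solutions}, along with energy solutions.

\begin{thm}\label{main}
Suppose that the Kato estimate holds with constant $K$. There are $p_0,C<\infty$, depending only on $\kappa$ and $K$, such that for $p_0\le p<\infty$ the energy solution $u$ of \eqref{op} with boundary data $f\in\cD$ satisfies
\begin{equation}\label{mainest}
\int_Z\sup_{\lambda>0}|u|^p\dd\mu+\int_0^\infty\!\!\int_Z\big|\nabla_{\lambda,x}|u|^{p/2}\big|^2\,\lambda\dd\mu\dd\lambda\le C\int_Z|f|^p\dd\mu .
\end{equation}
The same is true for elliptic equations, with the variable $t$ omitted throughout.
\end{thm}

By density, $f\mapsto u$ extends to $L^p(\mu)$, and $u(\lambda,\cdot)\to f$ almost everywhere and in $L^p(\mu)$ as $\lambda\to0$.

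We state two consequences. Ataei, Egert and Nystr\"om \cite{AtEN} proved \eqref{kato} for $X=\R^n$ and $\mathrm dm=w\dd x$ with a Muckenhoupt weight $w\in A_2(\R^n)$. They anticipated applications to boundary value problems for weighted parabolic operators, a direction proposed in \cite[Sec.~14]{AEN2}. Theorem~\ref{main} turns their result into the solution of the Dirichlet problem. We write $\Delta_r(x,t)\coloneqq\{|y-x|<r,\ |s-t|<r^2\}$ and $N_*u(z)\coloneqq\sup\{|u(\lambda,z')|:\lambda>0,\ z'\in\Delta_\lambda(z)\}$.

\begin{cor}\label{weighted}
Let $w\in A_2(\R^n)$ and $\mathrm d\mu=w\dd x\dd t$. There is $p_0<\infty$, depending only on $n$, $\kappa$ and $[w]_{A_2}$, with the following property. For $p_0\le p<\infty$ and $f\in L^p(\mu)$, the equation
\[
w(x)\,\partial_tu=\operatorname{div}\big(w(x)A(x,t)\nabla_{\lambda,x}u\big)\quad\text{in }\R^{n+2}_+,
\]
with the Euclidean divergence, has a weak solution that converges non-tangentially to $f$ almost everywhere and satisfies $\|N_*u\|_p\le C\|f\|_p$. Parabolic measure with pole $(\lambda,z)$ is absolutely continuous with respect to $\mu$, and its density has $L^{p'}(\mu)$-norm at most $C\mu(\Delta_\lambda(z))^{-1/p}$.
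\end{cor}

The second consequence involves no hypothesis on the base space.

\begin{cor}\label{symmetric}
Suppose that $B$ is symmetric and independent of $t$, while $a,b,c$ are arbitrary. Then \eqref{mainest} and its elliptic counterpart hold over every measure space with a gradient, with $p_0$ and $C$ depending only on $\kappa$.
\end{cor}

This covers $\R^n$ with bounds independent of $n$, arbitrary weighted Riemannian manifolds, cylinders over arbitrary open sets with lateral Dirichlet, Neumann or mixed conditions, and Wiener space.

Solvability in $L^p$ requires some control of the coefficients in the transversal direction \cite{CFK}. For real symmetric $\lambda$-independent elliptic equations, Jerison and Kenig \cite{JK} obtained it with $p=2$ from a Rellich identity, extending Dahlberg's theorem \cite{Dahlberg}. That identity is lost without symmetry. Kenig, Koch, Pipher and Toro \cite{KKPT} treated non-symmetric matrices in the plane and showed that $p_0$ can be arbitrarily large. Higher dimensions had to wait for the solution of the Kato problem \cite{AHLMcT} and were settled by Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP}; see also \cite{KKiPT}. Their theorem was extended to $A_2$-weighted elliptic equations by Hofmann, Le and Morris \cite{HLM}, to unweighted parabolic equations by Auscher, Egert and Nystr\"om \cite{AEN1}, and to elliptic equations with an antisymmetric part in BMO in \cite{HLMP}.

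In all of these higher-dimensional results the Kato estimate is one ingredient among many. The proofs also use De Giorgi--Nash--Moser theory, higher integrability in Hodge decompositions, sawtooth domains, and the doubling property of elliptic or parabolic measure. None of these is available in the setting of Theorem~\ref{main}, where there is not even a metric. We keep one idea from \cite{HKMP}, namely to correct the function $\lambda$ by resolvents of the tangential operator applied to $\divx b$, and to use the analogous corrector for $\divx c$. (An exact corrected height function is used for periodic coefficients in \cite{N}.) The rest of the argument is different and has three parts.

\begin{itemize}
\item The correctors are made bounded by a nonlinear truncation of their source term. They give an approximate Green formula whose errors are governed by a potential $V$. The Kato estimate enters only once, to prove a Carleson-type condition for $V$ in which slowly varying weights replace cubes.
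\item We solve $(\cL+V)q=0$ with boundary value $1$, so that $q$ is the probability of reaching the boundary when paths are killed at rate $V$. The main step shows that functions supported where $q$ is very small satisfy a Hardy inequality with small constant. It combines Moser's logarithm \cite{Moser} with a stopping time along vertical lines.
\item We apply the Green formula to $|u|^pe^{Mq^2}$. For large $M$ and $p\ge8M$ this is a subsolution whose dissipation absorbs $V$.
\end{itemize}

The last step is modelled on the reverse H\"older inequality for exponentials of BMO martingales \cite{Kazamaki}, although no probability is used. We have not tried to optimize $p_0$, and we do not address a converse to Theorem~\ref{main}.

Section~\ref{prelim} fixes the setting. The three parts of the proof occupy Sections~\ref{correctors}--\ref{green}, Sections~\ref{survival}--\ref{hardy} and Section~\ref{proof}. The corollaries are proved in Section~\ref{applications}.

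\section{Preliminaries and basic assumptions}\label{prelim}

\subsection{The base space}\label{base}
Let $(X,m)$ be $\sigma$-finite with $L^2(m)$ separable, and let $n\in\mathbb N\cup\{\infty\}$, where $\R^\infty\coloneqq\ell^2$. Functions are real-valued. A \emph{gradient} is a closed, densely defined operator $\gradx\colon H^1\subset L^2(m)\to L^2(m;\R^n)$ such that
\begin{equation}\label{chain}
F(v)\in H^1,\qquad \gradx F(v)=\sum_i\partial_iF(v)\gradx v_i,
\end{equation}
whenever $v=(v_1,\dots,v_N)\in(H^1)^N$ and $F\in C^1(\R^N)$ is Lipschitz with $F(0)=0$. We put $\divx\coloneqq-\gradx^*$ and give constants the gradient zero. By approximation and closedness, $H^1+\R$ is stable under maxima, and $|\gradx\max(v_1,v_2)|\le|\gradx v_1|+|\gradx v_2|$.

The Sobolev spaces of a weighted manifold, with any of the usual boundary conditions, fit this definition after choosing a measurable orthonormal frame. So does the Malliavin derivative.

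We set $\cV\coloneqq L^2(\R;H^1)$ and $\nabla\coloneqq(\partial_\lambda,\gradx)$. The symbol $\|\cdot\|$ is the norm of $L^2(\mu)$. An integral $\int$ without a differential is over $Z$ with respect to $\mu$, and $\iint_I$ is over $I\times Z$ with respect to $\mathrm d\lambda\dd\mu$. In the elliptic case $Z=X$, $\partial_t=0$, and every translation or average in time is the identity. The proofs then apply verbatim.

\subsection{The coefficients}
The matrix $A$ in \eqref{op} is measurable on $Z$ and, for some $\kappa\in(0,1]$,
\[
A\xi\cdot\xi\ge\kappa|\xi|^2,\qquad|A\xi|\le\kappa^{-1}|\xi|\qquad(\xi\in\R^{1+n}).
\]
We write $|\xi|_A^2\coloneqq A\xi\cdot\xi$. The components of $A\nabla u$ are
\[
(A\nabla u)_\perp=a\partial_\lambda u+b\cdot\gradx u,\qquad(A\nabla u)_\parallel=c\,\partial_\lambda u+B\gradx u.
\]

\subsection{Rules of calculus}\label{calculus}
Expressions $\divx\xi+f$ with $\xi\in L^2$ and $f\in L^1+L^2$ act on $\cV\cap L^\infty$. They can be multiplied by bounded $y\in\cV+\R$ through $y\divx\xi=\divx(y\xi)-\xi\cdot\gradx y$. Let $\cA$ consist of all $v\in\cV\cap L^\infty$ for which $\partial_tv$ is such an expression. If $v\in\cA^N$, $y\in\cA$ and $F\in C^2(\R^N)$ with $F(0)=0$, then $F(v)\in\cA$ and
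\[
\partial_tF(v)=\sum_i\partial_iF(v)\,\partial_tv_i,\qquad\langle\partial_tv_i,y\rangle=-\langle\partial_ty,v_i\rangle .
\]
Indeed, these identities are clear after mollification in $t$. Mollification commutes with $\gradx$ and converges in $\cV$, in $L^1$, in $L^2$ and, along a subsequence, boundedly almost everywhere. In the same way, $\langle\partial_tv,F(v)\rangle=0$ if $v\in\cV$, $\partial_tv\in\cV^*$ and $F$ is as in \eqref{chain}. Taking $F$ monotone gives the weak maximum principle.

On a strip $(0,R)\times Z$ we use the space $\cV_R$ of all $u\in L^2((0,R);\cV)$ with $\partial_\lambda u\in L^2$, and test functions that vanish at $\lambda=0$ and $\lambda=R$. The same rules apply. For bounded $u_i\in\cV_R+\R$ with $\cL u_i\in L^1$ they give
\begin{equation}\label{ito}
\cL F(u)=\sum_i\partial_iF(u)\,\cL u_i-\sum_{i,j}\partial_i\partial_jF(u)\,A\nabla u_i\cdot\nabla u_j .
\end{equation}
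If $\Phi$ is such a function and $\varphi\in C_0^\infty(0,R)$, then
\begin{equation}\label{average}
\partial_t\!\int\!\varphi\Phi\dd\lambda=\divx\!\int\!\varphi\,(A\nabla\Phi)_\parallel\dd\lambda-\int\!\varphi'(A\nabla\Phi)_\perp\dd\lambda+\int\!\varphi\,\cL\Phi\dd\lambda .
\end{equation}

\subsection{The tangential operator}
By Lions' theorem \cite{Lions}, for $r>0$ and $f\in\cV^*$ there is a unique $v\in\cV$ with $\partial_tv\in\cV^*$ and $v+r^2\cH v=f$. We write $v=\cE_rf$. The part of $\cH$ in $L^2(\mu)$ is maximal accretive, and its adjoint is $-\partial_t-\divx B^\top\gradx$. The energy identity gives $\|\cE_rf\|^2+\kappa\|r\gradx\cE_rf\|^2\le\|f\|^2$, and likewise for $\cE_r^*$. By duality,
\begin{equation}\label{res}
\|r\cE_r\divx\xi\|\le\kappa^{-1/2}\|\xi\|,\qquad\|r\cE_r^*\divx\xi\|\le\kappa^{-1/2}\|\xi\| .
\end{equation}
Both resolvents preserve boundedness. We use \eqref{kato} only through
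\begin{equation}\label{quadratic}
\sum_{r\in2^{\mathbb Z}}\|r\cE_r\divx\xi\|^2+\|r\cE_r^*\divx\xi\|^2\le CK^2\|\xi\|^2 .
\end{equation}
To see this, note that $\sum_r|r\sqrt z/(1+r^2z)|$ is bounded on the right half-plane. Von Neumann's inequality \cite[Thm.~7.1.7]{Haase} and averaging over signs yield $\sum_r\|r\sqrt{\cH^*}\cE_r^*f\|^2\le C\|f\|^2$. By duality and \eqref{kato}, we get $\|\sum_rr\gradx\cE_rf_r\|^2\le CK^2\sum_r\|f_r\|^2$. This is dual to the bound for $\cE_r^*$ in \eqref{quadratic}, and the other bound is symmetric.

\subsection{Energy solutions and two reductions}\label{solutions}
Let $\cD\coloneqq\{f\in\cV\cap L^\infty:\partial_tf\in L^2\}$. Truncation and mollification in time show that $\cD$ is dense in $L^p(\mu)$ for $2\le p<\infty$.

Given $f\in\cD$ and $R>0$, Lions' theorem provides a unique $u^R\in\cV_R$ with $\cL u^R=0$, $u^R(0)=f$ and $u^R(R)=0$. Coercivity comes from the Poincar\'e inequality in $\lambda$. We extend $u^R$ by zero to $\lambda>R$. By the maximum principle, $|u^R|\le\|f\|_\infty$, and $u^R$ increases with $R$ if $f\ge0$. Testing with $u^R-(1-\lambda)_+f$ shows that $\iint|\nabla u^R|^2$ is bounded for $R\ge1$. Splitting $f=f_+-f_-$, we see that $u^R$ converges as $R\to\infty$ to a bounded solution $u$ with $\nabla u\in L^2$ and $u(0)=f$. This is the \emph{energy solution}. We always use the representative that is continuous in $\lambda$.

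By lower semicontinuity, it suffices to prove \eqref{mainest} for $u^R$, uniformly in $R$.

We may also assume that
\begin{equation}\label{qual}
b,c\in L^2(\mu),
\end{equation}
provided that their norms do not enter the estimates. Indeed, replace $b,c$ by $b1_E,c1_E$, where $\mu(E)<\infty$. The new matrix $A_E$ has the same constants $\kappa$ and $K$, and the corresponding solutions satisfy
\[
\kappa^2\iint|\nabla(u_E^R-u^R)|^2\le\iint|(A-A_E)\nabla u^R|^2\longrightarrow0\qquad(E\uparrow Z).
\]
In particular $\sup_\lambda|u^R_E-u^R|\to0$ in $L^2(\mu)$, and Fatou's lemma applies. From now on we assume \eqref{kato} and \eqref{qual}.

\subsection{Constants and scaling}
A constant is \emph{structural} if it depends only on $\kappa$ and $K$. The symbols $\lesssim$ and $C$ refer to structural constants, and further dependence is shown by subscripts. Replacing $(\gradx,\lambda,t)$ by $(\ell\gradx,\lambda/\ell,t/\ell^2)$ preserves $\kappa$ and $K$, so any one length can be normalized to $1$.

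\section{Bounded correctors}\label{correctors}

In this section $r\in2^{\mathbb Z}$, and we abbreviate
\[
D\coloneqq r\gradx,\qquad\Div\coloneqq r\divx,\qquad T\coloneqq r^2\partial_t .
\]

\subsection{Construction}
Fix $\chi\in C_0^\infty(\R)$ with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and $|\chi'|\le\kappa^{3/2}/2$. By \eqref{res} and \eqref{qual}, the right-hand sides of
\[
\gamma_r=r\cE_r^*\divx\big(\chi(\gamma_r)b\big),\qquad\tg_r=r\cE_r\divx\big(\chi(\tg_r)c\big)
\]
define contractions of $L^2(\mu)$ with constant $1/2$. We let $\gamma_r,\tg_r$ be their fixed points. Write $\gamma=\gamma_r$, $\tg=\tg_r$, $\gamma'=\gamma_{r/2}$ and $\beta\coloneqq\gamma-\gamma'/2$. Then
\begin{align}
-T\gamma&=\Div\big(B^\top D\gamma+\chi(\gamma)b\big)-\gamma,\label{eqg}\\
-T\gamma'&=\Div\big(B^\top D\gamma'+2\chi(\gamma')b\big)-4\gamma',\notag\\
-T\beta&=\Div\big(B^\top D\beta+(\chi(\gamma)-\chi(\gamma'))b\big)-\gamma+2\gamma',\label{eqb}\\
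T\tg&=\Div\big(BD\tg+\chi(\tg)c\big)-\tg .\label{eqt}
\end{align}
Test \eqref{eqg} with a monotone function of $\gamma$ that vanishes exactly on the convex hull of $\operatorname{supp}\chi$. The source term drops out, so $\gamma$ takes its values in this interval. The same holds for $\tg$. Thus all four functions belong to $\cA$, and
\[
g_r\coloneqq\big(\gamma^2+\gamma'^2+\tg^2\big)^{1/2}\lesssim1 .
\]
The contraction property gives $\|\gamma_r\|\le2\|r\cE_r^*\divx b\|$, and similarly for $\tg_r$. Hence \eqref{quadratic} yields the qualitative bound
\begin{equation}\label{finite}
\sum_r\|g_r\|^2<\infty .
\end{equation}
The error terms below are controlled by
\[
\fc_r\coloneqq g_r^2+\gamma^2|D\gamma|^2+|D\beta|^2+(\beta^2+\gamma^4+\gamma'^4)|D\tg|^2 .
\]

\subsection{Weighted energy estimates}

\begin{defn}
A pair $(W,e)$ of non-negative functions $W\in\cA+\R$ and $e\in L^1$ is \emph{admissible} at scale $r$ if $TW=\Div\xi+f$ with
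\[
|DW|+|\xi|\le\sqrt{We},\qquad|f|\le e+\sqrt{We}.
\]
\end{defn}

The product rule gives two ways of producing such pairs.
\begin{enumerate}
\item[(a)] If $v\in\cA$ and $Tv=\Div\xi+f_1+f_2$ with $f_1\in L^2$ and $f_2\in L^1$, then $\big(v^2,C(|Dv|^2+|\xi|^2+f_1^2+|vf_2|)\big)$ is admissible.
\item[(b)] If $(W_1,e_1)$ and $(W_2,e_2)$ are admissible, then so is the pair formed by $W_1W_2$ and $C(W_1e_2+W_2e_1)$.
\end{enumerate}

\begin{lem}\label{cacc}
If $(W,e)$ is admissible and $W\in\cA\cap L^1$, then
\begin{align*}
\mathrm{(i)}&\quad\int(|D\gamma|^2+|D\tg|^2)W\lesssim\int(W+e),\\
\mathrm{(ii)}&\quad\int\fc_rW\lesssim\int(g_r^2W+e).
\end{align*}
\end{lem}

\begin{proof}
Each $v\in\{\gamma,\gamma',\beta,\tg\}$ solves an equation $\pm Tv=\Div(\widehat BDv+\Xi)+Y$, where $\widehat B\in\{B,B^\top\}$ and $|v|+|\Xi|+|Y|\lesssim1$. Let $F(v)=v^2$ or $F(v)=v^4$, so that $F'^2\lesssim FF''\lesssim F''$. We test the equation with $F'(v)W$. Up to sign, the time term is $\langle TW,F(v)\rangle$, and we obtain
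\begin{align*}
\int F''|Dv|^2W&\lesssim\int\big(F''|\Xi||Dv|+|F'Y|\big)W\\
&\quad+\int|F'|(|Dv|+|\Xi|)\sqrt{We}+\int F\,\big(e+\sqrt{We}\big).
\end{align*}
With $e_v\coloneqq F''(|Dv|^2+|\Xi|^2)+|F'Y|$, Young's inequality gives
\begin{equation}\label{basic}
\int e_vW\lesssim\int\big(F''|\Xi|^2+|F'Y|+F\big)W+\int e .
\end{equation}
The choices $F(v)=\gamma^2$ and $F(v)=\tg^2$ prove (i).

Now let $F(v)$ be one of $\beta^2,\gamma^4,\gamma'^4$. Since $|\Xi|+|Y|\lesssim g_r$ in \eqref{eqb}, the right-hand side of \eqref{basic} is at most $C\int(g_r^2W+e)$ in all three cases. This handles the terms $\gamma^2|D\gamma|^2$ and $|D\beta|^2$ in $\fc_r$. Moreover, $(F(v),Ce_v)$ is admissible by the chain rule. By (b), so is $(F(v)W,C(e+e_vW))$. Applying (i) to this pair yields $\int F(v)|D\tg|^2W\lesssim\int(g_r^2W+e)$, which completes the proof of (ii).
\end{proof}

\subsection{The transversal flux}
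The transversal flux of the corrected height $\lambda+r\gamma_r$ for the adjoint equation is
\[
a_r\coloneqq a+c\cdot D\gamma_r .
\]
It need not be bounded or positive. The next lemma shows that it is positive in a weak sense, and that its increments between scales are weakly quadratic in the correctors.

\begin{lem}\label{flux}
We have $|a_r-a_{r/2}|^2\lesssim\fc_r$. Moreover, the following hold for $y\in\cA\cap L^1$.
\begin{enumerate}
\item[(i)] If $y\ge0$ and $Ty\in L^2$, then
\[
\int a_ry\ge\kappa\int y-C\int\sqrt{\fc_r}\,(y+|Dy|+|Ty|).
\]
\item[(ii)] If $Ty=\Div\xi+f$, then
\[
\Big|\int(a_r-a_{r/2})y\Big|\lesssim\int\big(\fc_r|y|+\sqrt{\fc_r}\,(|Dy|+|\xi|)+g_r|f|\big).
\]
\item[(iii)] If $(y,e)$ is admissible, then $|\int(a_r-a_{r/2})y|\lesssim\int(g_r^2y+e)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim follows from $a_r-a_{r/2}=c\cdot D\beta$.

We multiply \eqref{eqg} by $\gamma$ and use the result to eliminate $BD\gamma\cdot D\gamma$ from $|(1,D\gamma)|_A^2$. This gives
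\begin{align*}
a_r&=|(1,D\gamma)|_A^2+\gamma^2-(1-\chi(\gamma))\,b\cdot D\gamma\\
&\quad-\tfrac12T(\gamma^2)-\Div\big(\gamma(B^\top D\gamma+\chi(\gamma)b)\big).
\end{align*}
Since $1-\chi(\gamma)\lesssim|\gamma|$ and $|\gamma|(1+|D\gamma|)\lesssim\sqrt{\fc_r}$, part (i) follows.

Next, multiply \eqref{eqt} by $\beta$ and \eqref{eqb} by $\tg$, and subtract. The terms $BD\tg\cdot D\beta$ cancel. With $\chi_0\coloneqq\chi(\gamma)-\chi(\gamma')$ we find
\[
c\cdot D\beta=\pi+\Div\Theta-T(\beta\tg),
\]
where
\begin{align*}
\pi&=(1-\chi(\tg))\,c\cdot D\beta+\chi_0\,b\cdot D\tg-\tfrac32\gamma'\tg,\\
\Theta&=\beta\big(BD\tg+\chi(\tg)c\big)-\tg\big(B^\top D\beta+\chi_0b\big).
\end{align*}
As $\chi=1$ near zero, $|\chi_0|\lesssim|\gamma|^3+|\gamma'|^3$. Therefore $|\pi|+|\Theta|^2+|D(\beta\tg)|^2\lesssim\fc_r$ and $|\beta\tg|\lesssim g_r$, which proves (ii). Part (iii) follows from (ii), Young's inequality and Lemma~\ref{cacc}(ii).
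\end{proof}

\subsection{The Carleson-type estimate}
The following weights play the role of cubes.

\begin{defn}
A \emph{test weight at scale $\ell$} is a bounded, non-negative $\sigma\in\cV$ such that $\ell^2|\partial_t\sigma|\le\sigma$ almost everywhere and $\ell\|\gradx\sigma\|\le\|\sigma\|$.
\end{defn}

By (a), for every $r\le\ell$ there is a pair $(\sigma^2,e)$, admissible at scale $r$, with $\int e\lesssim(r/\ell)^2\|\sigma\|^2$. In particular, Lemma~\ref{cacc}(i) gives
\begin{equation}\label{single}
\|\sigma D\gamma_r\|+\|\sigma a_r\|\lesssim\|\sigma\|\qquad(r\le\ell).
\end{equation}

\begin{prop}\label{carleson}
If $\sigma$ is a test weight at scale $\ell$, then
\[
\sum_{r\le\ell}\int\fc_r\sigma^2\lesssim\|\sigma\|^2 .
\]
\end{prop}

\begin{proof}
By Lemma~\ref{cacc}(ii), it suffices to bound $\sum_{r\le\ell}\|\sigma\gamma_r\|^2$ and the corresponding sum for $\tg_r$. The two are treated alike. By \eqref{eqg},
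\begin{align*}
(1+r^2\cH^*)(\sigma\gamma)&=\Div(\sigma b)-\Div\big(\sigma(1-\chi(\gamma))b\big)-\chi(\gamma)b\cdot D\sigma\\
&\quad-\gamma\,T\sigma-\Div(\gamma B^\top D\sigma)-B^\top D\gamma\cdot D\sigma .
\end{align*}
We pair this with $v\coloneqq\cE_r(\sigma\gamma)\in\cA$. The left-hand side becomes $\|\sigma\gamma\|^2$. On the right, the first term contributes at most $\|r\cE_r^*\divx(\sigma b)\|\|\sigma\gamma\|$. By the choice of $\chi$, the second contributes at most $\frac12\|\sigma\gamma\|^2$. For the last term we use (a) and Lemma~\ref{cacc}(i), which give $\|vD\gamma\|\lesssim\|\sigma\gamma\|$. The other terms need only $\|v\|+\|Dv\|\lesssim\|\sigma\gamma\|$. Hence
\[
\|\sigma\gamma_r\|\le2\|r\cE_r^*\divx(\sigma b)\|+C(r/\ell)\|\sigma\| .
\]
It remains to square, sum in $r$ and apply \eqref{quadratic} to $\xi=\sigma b$.
\end{proof}

\section{An approximate Green formula}\label{green}

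For $k\in\mathbb Z$ put
\[
\lambda_k\coloneqq2^{-k},\qquad J_k\coloneqq[\lambda_k,2\lambda_k],\qquad I_k\coloneqq J_k\cup J_{k+1}.
\]
Let $\eta\le1/4$ be a power of $2$ and set $r_k\coloneqq\eta\lambda_k$. From now on $\gamma_k,g_k,\fc_k,a_k$ denote the objects of Section~\ref{correctors} at scale $r_k$, and $D,T$ refer to the same scale.

Fix a smooth non-increasing $\zeta\colon\R\to[0,1]$ that equals $1$ near $(-\infty,1]$ and $0$ near $[2,\infty)$. Define
\[
\alpha_k(\lambda)\coloneqq\lambda\zeta(\lambda/\lambda_k)-\lambda\zeta(\lambda/\lambda_{k+1})\ge0,\qquad G_k\coloneqq\alpha_k+r_k\alpha_k'\gamma_k .
\]
These functions are supported in $I_k$, and $|G_k-\alpha_k|\lesssim\eta\lambda$. For $\eta$ below a structural threshold, which we assume, we therefore have
\begin{equation}\label{positive}
\sum_{k=i}^{l}G_k\ge\frac\lambda2\quad\text{on }[\lambda_l,\lambda_i]\times Z,\qquad\sum_k|G_k|\lesssim\lambda .
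\end{equation}
The kernel $\varphi_k\coloneqq-(\lambda\zeta(\lambda/\lambda_k))''$ is supported in the interior of $J_k$ and has integral $1$, and $-\alpha_k''=\varphi_k-\varphi_{k+1}$. Given $\Phi$, we write
\[
\Phi_k\coloneqq\int\varphi_k\Phi\dd\lambda,\qquad\widehat\Phi_k\coloneqq\int\alpha_k'\Phi\dd\lambda=-\int\alpha_k\partial_\lambda\Phi\dd\lambda .
\]

\begin{lem}\label{greenlem}
Let $\Phi\in\cV_R+\R$ be bounded with $\cL\Phi\in L^1$, and let $I_k\subset(0,R)$. Let $0\le\rho\in\cV\cap L^1\cap L^\infty$ with $\partial_t\rho\in L^1\cap L^2$. Then
\begin{equation}\label{greenid}
\iint\rho\,G_k\,\cL\Phi=\int\rho\,a_k(\Phi_k-\Phi_{k+1})-\iint\alpha_k\Phi\,\partial_t\rho+\mathcal R_k,
\end{equation}
where
\[
|\mathcal R_k|\le C_\eta\iint_{I_k}|\nabla\Phi|\big(|\gamma_k|\rho+\lambda|\gradx\rho|+\lambda^2|\partial_t\rho|\big)+C\int|\widehat\Phi_k||D\gamma_k||\gradx\rho| .
\]
The same holds for $\rho=1$, provided that $\Phi,\nabla\Phi\in L^1$ and
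\begin{equation}\label{one}
\iint\alpha_k\,\cL\Phi=\iint\alpha_k'(A\nabla\Phi)_\perp .
\end{equation}
\end{lem}

\begin{proof}
Write $\theta\coloneqq r_k\gamma_k$, so that $\gradx\theta=D\gamma_k$. Expanding the weak formulation, we see that the left-hand side of \eqref{greenid} equals
\begin{align*}
&\iint\alpha_k'\rho\,a_k\,\partial_\lambda\Phi-\iint\alpha_k\Phi\,\partial_t\rho\\
&+\iint\alpha_k''\rho\,\theta\,(A\nabla\Phi)_\perp+\iint G_k(A\nabla\Phi)_\parallel\cdot\gradx\rho\\
&+\langle\partial_t\widehat\Phi_k,\rho\theta\rangle+\int\rho\,(B^\top\gradx\theta+b)\cdot\gradx\widehat\Phi_k .
\end{align*}
The first line gives the two explicit terms in \eqref{greenid}, and the second obeys the bound for $\mathcal R_k$. Testing \eqref{eqg} with $\rho\widehat\Phi_k$, which lies in $\cA$ by \eqref{average}, turns the third line into
\[
\int(1-\chi(\gamma_k))\rho\,b\cdot\gradx\widehat\Phi_k-\int\widehat\Phi_k\Big(\frac{\rho\gamma_k}{r_k}+\theta\,\partial_t\rho+(B^\top\gradx\theta+\chi(\gamma_k)b)\cdot\gradx\rho\Big).
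\]
We conclude by using $\lambda_k^{-1}|\widehat\Phi_k|+|\gradx\widehat\Phi_k|\lesssim\int_{I_k}|\nabla\Phi|\dd\lambda$.
\end{proof}

When $\rho$ does not depend on $k$, we sum the main terms by parts:
\begin{equation}\label{abel}
\sum_{k=0}^{l}a_k(\Phi_k-\Phi_{k+1})=a_0\Phi_0-a_l\Phi_{l+1}-\sum_{k=0}^{l-1}(a_k-a_{k+1})\Phi_{k+1}.
\end{equation}
The factor $\eta^2$ in the next lemma will allow us to absorb part of the last sum.

\begin{lem}\label{increments}
Let $U\ge0$ satisfy the hypotheses on $\Phi$ in Lemma~\ref{greenlem}, and suppose that $Q\coloneqq|\nabla U|^2/U+|\cL U|$ is integrable.
\begin{enumerate}
\item[(i)] If $U\in\cV_R\cap L^1$, then
\begin{align*}
\Big|\int(a_k-a_{k+1})U_{k+1}\Big|&\lesssim\iint_{I_k}\Big(\frac{g_k^2U}\lambda+\eta^2\lambda Q\Big),\\
\Big|\int a_kU_{k+1}\Big|&\lesssim\iint_{I_k}\Big(\frac U\lambda+\lambda Q\Big).
\end{align*}
\item[(ii)] If $U\le2$, $k\ge0$, and $\sigma$ is a test weight at scale $1$ with $\|\sigma\|=1$, then
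\[
\Big|\int\sigma^2(a_k-a_{k+1})U_{k+1}\Big|\lesssim\int g_k^2\sigma^2+\lambda_k^2+\eta^2\iint_{I_k}\lambda Q\sigma^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The kernel $\varphi_{k+1}$ is the difference of two non-negative smooth kernels supported in $J_{k+1}$, each a dilate of a fixed function. Let $\varphi$ be one of them and put $W\coloneqq\int\varphi U\dd\lambda$. Since $\varphi\ge0$, we have $|\varphi'|^2\le2\|\varphi''\|_\infty\varphi\lesssim\lambda_k^{-3}\varphi$. By \eqref{average} and the Cauchy--Schwarz inequality, $(W,e)$ is admissible at scale $r_k$ with $e=C\eta^2\lambda_k\int_{I_k}Q\dd\lambda$.

Part (i) now follows from Lemma~\ref{flux}(iii) and Lemma~\ref{cacc}(i). For (ii), we first multiply by $\sigma^2$, using (b).
\end{proof}

\section{A lower bound for the survival function}\label{survival}

Let $S>0$. We call a non-negative $V\in L^1\cap L^\infty$ on $(0,S)\times Z$ a \emph{Carleson potential} if
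\begin{equation}\label{potential}
\lambda^2V\le C_0,\qquad\iint_{(0,2\ell)}\lambda V\sigma^2\le C_0\|\sigma\|^2
\end{equation}
for every $\ell>0$ and every test weight $\sigma$ at scale $\ell$. In our application $C_0$ is structural, and we treat it as such.

Lions' theorem provides $q$ with $1-q\in\cV_S$ and
\[
\cL q+Vq=0,\qquad q(0)=q(S)=1 .
\]
By the maximum principle, $0\le q\le1$. We have no uniform pointwise lower bound for $q$ at our disposal. The following substitute is the core of the paper.

\begin{prop}\label{lower}
There is a structural $s_0>0$ with the following property. For every $\tau\in(0,1)$ there is $\varepsilon\in(0,1/2)$, depending only on $\tau$ and the structural constants, such that
\[
\int_{\{q(\Lambda,\cdot)>\varepsilon\}}\sigma^2\ge s_0\|\sigma\|^2
\]
whenever $0<\Lambda\le S/4$ and $\sigma$ is a test weight at scale $\tau\Lambda$.
\end{prop}

\begin{proof}
We normalize $\tau\Lambda=1$ and $\|\sigma\|=1$. Translating $\sigma$ in time by at most $1$ then changes it pointwise by a bounded factor. For small $\varepsilon$ put
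\[
L\coloneqq\log(1+1/\varepsilon),\qquad\Psi\coloneqq L^{-1}\log(1+q/\varepsilon).
\]
Then $0\le\Psi\le1$, $\Psi(0)=1$, and \eqref{ito} gives
\begin{equation}\label{logeq}
L|\nabla\Psi|_A^2-V/L\le\cL\Psi\le L|\nabla\Psi|_A^2 .
\end{equation}
We shall find a structural $s_1>0$ such that, for $L$ large depending on $\tau$,
\begin{equation}\label{goal}
\|\sigma\Psi(\Lambda)\|\ge s_1 .
\end{equation}
Since $\Psi\le1/L$ where $q\le\varepsilon$, this proves the proposition with $s_0=s_1^2/2$.

\subsection*{Step 1: The gradient of $\Psi$ is small}
Set
\[
\cN_k\coloneqq\iint_{I_k}\lambda\big(L|\nabla\Psi|^2+|\cL\Psi|\big)\sigma^2,\qquad\cN\coloneqq\sum_{k\ge0}\cN_k<\infty .
\]
We claim that
\begin{equation}\label{mass}
\cN\lesssim1,\qquad L\iint_{(1,\Lambda)}|\nabla\Psi|^2\sigma^2\le C_\tau .
\end{equation}

First test \eqref{logeq} with $\varphi^2\sigma^2$, where $\varphi\in C_0^\infty(1/2,S)$. Moving $\partial_t$ onto $\sigma^2$ and using Young's inequality, we get $L\iint\varphi^2\sigma^2|\nabla\Psi|^2\le C_\varphi$. This proves the second bound in \eqref{mass}. It also bounds the part of $\cN$ coming from $J_0$ by a structural constant.

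Next, sum \eqref{greenid} over $0\le k\le l$ with $\rho=\sigma^2$ and $\Phi=1+\Psi$, and let $l\to\infty$. By \eqref{positive}, \eqref{potential}, \eqref{logeq} and the bound on $J_0$, the left-hand side is at least $\cN/C-C$. On the right, the terms with $\partial_t\rho$ sum to at most $C$. By \eqref{single},
\[
|\mathcal R_k|\le C_\eta\,\cN_k^{1/2}(\|\sigma\gamma_k\|+\lambda_k)+C\lambda_k .
\]
The main terms are estimated by \eqref{abel}, \eqref{single} and Lemma~\ref{increments}(ii). In view of Proposition~\ref{carleson}, we arrive at
\[
\cN\le C\eta^2\cN+C_\eta(1+\cN^{1/2}).
\]
A small structural choice of $\eta$ gives \eqref{mass}. Since \eqref{mass} does not involve $\eta$, we are free to choose $\eta$ anew below.

\subsection*{Step 2: Smoothing in time}
Let $j\ge1$ be large, and suppose that
\[
\vartheta\coloneqq2^{-j}+jL^{-1/2}\le1 .
\]
We call a sequence $(f_k)_{k\ge j}$ in $L^2(\mu)$ \emph{small} if $(\sum_{k\ge j}\|f_k\|^2)^{1/2}=O(\vartheta)$. Constants in $O(\cdot)$ may depend on $\eta$ and on the level $s$ introduced in Step 3, but not on $j$, $L$ or $\tau$.

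Fix non-negative $\varphi\in C_0^\infty(1,2)$ and $\mathcal P\in C_0^\infty(-1,1)$ with integral $1$. Writing $f^h(x,t)\coloneqq f(x,t+h)$, we define
\[
\bP_k\coloneqq\int\lambda_k^{-1}\varphi(\lambda/\lambda_k)\Psi\dd\lambda,\qquad\tP_k\coloneqq\int\lambda_k^{-2}\mathcal P(h/\lambda_k^2)\,\bP_k^{\,h}\dd h .
\]
Both take values in $[0,1]$. We claim that the sequences
\begin{equation}\label{smallseq}
\sigma(\tP_k-\bP_k),\quad\sigma(\tP_k-\Psi_k),\quad\sigma(\tP_k-\tP_{k+1}),\quad\lambda_k\sigma\gradx\tP_k,\quad\lambda_k^2\sigma\partial_t\tP_k
\end{equation}
are small.

Any two averages of $\Psi$ over $I_k$, with kernels of integral $1$ and size $C/\lambda_k$, differ by at most $C\int_{I_k}|\partial_\lambda\Psi|\dd\lambda$. Their distance in $L^2(\sigma^2\mu)$ is thus at most $C(\cN_k/L)^{1/2}$. The same bound holds for $\lambda_k\|\sigma\gradx\bP_k\|$ and $\lambda_k\|\sigma\gradx\tP_k\|$. Since $\int\mathcal P'=0$, it suffices to show that the numbers
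\[
d_k\coloneqq\sup_{|h|\le\lambda_k^2}\|\sigma(\bP_k^{\,h}-\bP_k)\|
\]
satisfy $\sum_{k\ge j}d_k^2\lesssim\vartheta^2$.

For $i\ge0$, \eqref{average} gives $\partial_t\bP_i=\divx\xi+f_1+f_2$ with
\[
\lambda_i^2\|\sigma\xi\|^2+\lambda_i^4\|\sigma f_1\|^2+\lambda_i^2\int\sigma^2|f_2|\lesssim\cN_i .
\]
Let $|h|\le\lambda_i^2$ and $v\coloneqq\bP_i^{\,h}-\bP_i=\int_0^h(\partial_t\bP_i)^{h'}\dd h'$. Pairing this identity with $\sigma^2v$ yields
\[
\|\sigma v\|^2\lesssim|h|\lambda_i^{-2}\big(\cN_i+\cN_i^{1/2}(\lambda_i+\|\sigma v\|)\big),
\]
and hence $\|\sigma v\|^2\lesssim|h|\lambda_i^{-2}(\cN_i+\lambda_i^2)$. We use this at the much coarser scale $i=k-j$ and telescope from $\bP_{k-j}$ to $\bP_k$. The result is
\[
d_k\lesssim2^{-j}\big(\cN_{k-j}^{1/2}+\lambda_{k-j}\big)+L^{-1/2}\sum_{i=k-j}^{k-1}\cN_i^{1/2}.
\]
The claim follows from \eqref{mass}.

\subsection*{Step 3: The stopped Green formula}
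For a level $s\in(0,1/4]$ and $k\ge j$, set
\[
\Psi_k^*\coloneqq\max_{j\le i\le k}\tP_i,\qquad w_k\coloneqq\sigma\,\zeta(\Psi_k^*/s),\qquad\rho_k\coloneqq\sigma w_k .
\]
The weights $\rho_k$ decrease in $k$. Since $\Psi(0)=1$, we have $\|\sigma(1-\tP_k)\|\to0$, and so $\|w_k\|\to0$.

The first derivatives of $\Psi_k^*$ are dominated by the sums of those of $\tP_j,\dots,\tP_k$, and $0\le\Psi_{k+1}^*-\Psi_k^*\le|\tP_{k+1}-\tP_k|$. As $\lambda_k=2^{i-k}\lambda_i$, it follows from \eqref{smallseq} and Young's convolution inequality that
\begin{equation}\label{smallw}
\lambda_k\gradx w_k,\qquad\lambda_k^2\partial_tw_k,\qquad w_k-w_{k+1}
\end{equation}
are small. So are $\lambda_k\gradx\sigma$ and $\lambda_k^2\partial_t\sigma$.

We apply \eqref{greenid} with $\Phi=\Psi$ and $\rho=\rho_k$, and sum over $j\le k\le l$. Because $\alpha_k\ge0$, we have $-C\eta\lambda\sigma^2\le\sum\rho_kG_k\le C\lambda\sigma^2$. By \eqref{logeq}, \eqref{mass} and \eqref{potential}, the left-hand side is at least $-C\eta-C/L$.

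The remainders sum to $O(\vartheta)$. For the first integral in the bound for $\mathcal R_k$, this follows from \eqref{mass}, \eqref{smallw} and Proposition~\ref{carleson}. For the second, put $v\coloneqq\widehat\Psi_k/\lambda_k$, so that $|v|\lesssim1$. By \eqref{average} and (a), the pair $(v^2,e)$ is admissible with
\[
e=C\lambda_k\int_{I_k}(|\nabla\Psi|^2+|\cL\Psi|)\dd\lambda\ge v^2 .
\]
By (b) and Lemma~\ref{cacc}(i), $\|\sigma vD\gamma_k\|^2\lesssim\cN_k+\lambda_k^2$. These numbers are summable, while $\lambda_k|\gradx\rho_k|$ is bounded by $\sigma$ times a small sequence.

The terms with $\partial_t\rho_k$ also sum to $O(\vartheta)$. Indeed, $\int\alpha_k\dd\lambda$ is a fixed multiple of $\lambda_k^2$. By Step 2 we may replace $\Psi$ by $\tP_k$ at the cost $O(\vartheta)$, so it remains to bound $\sum_k\lambda_k^2|x_k|$ for $x_k\coloneqq\int\tP_k\,\partial_t\rho_k$. We have $\lambda_j^2x_j=O(\vartheta)$ and
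\[
x_{k+1}-x_k=\int(\tP_{k+1}-\tP_k)\,\partial_t\rho_{k+1}-\int(\rho_{k+1}-\rho_k)\,\partial_t\tP_k .
\]
By \eqref{smallseq} and \eqref{smallw},
\[
\sum_{k\ge j}\lambda_k^2|x_k|\lesssim\lambda_j^2|x_j|+\sum_{k\ge j}\lambda_k^2|x_{k+1}-x_k|=O(\vartheta).
\]
Altogether, uniformly in $l$,
\begin{equation}\label{stopped}
\sum_{k=j}^l\int\rho_ka_k(\Psi_k-\Psi_{k+1})\ge-C\eta-O(\vartheta).
\end{equation}

\subsection*{Step 4: Using the positivity of the flux}
We sum by parts in \eqref{stopped} and let $l\to\infty$. The boundary term at $l$ disappears by \eqref{single}, because $\|w_l\|\to0$. The one at $j$ is at most $C\|\sigma\Psi_j\|$. The increments are
\[
\rho_ka_k-\rho_{k+1}a_{k+1}=\sigma\big[(w_k-w_{k+1})a_k+w_{k+1}(a_k-a_{k+1})\big].
\]
The sequence in brackets has norm $O(1)$ in $\ell^2(L^2)$. For its first part we use (a), Lemma~\ref{cacc}(i) and \eqref{smallw}, and for its second part Lemma~\ref{flux} and Proposition~\ref{carleson}. We may therefore replace each $\Psi_k$ by $\tP_k$, and we obtain
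\begin{equation}\label{balance}
\mathrm I+\mathrm{II}\le C\|\sigma\tP_j\|+C\eta+O(\vartheta),
\end{equation}
where
\[
\mathrm I\coloneqq\sum_{k\ge j}\int a_k(\rho_k-\rho_{k+1})\tP_{k+1},\qquad\mathrm{II}\coloneqq\sum_{k\ge j}\int(a_k-a_{k+1})\rho_{k+1}\tP_{k+1}.
\]

In $\mathrm I$ we apply Lemma~\ref{flux}(i) to $y=(\rho_k-\rho_{k+1})\tP_{k+1}\ge0$. Here $y+|Dy|+|Ty|$ is bounded by $\sigma$ times a small sequence, so the errors sum to $O(\vartheta)$ by Proposition~\ref{carleson}. Where $\rho_k\ne\rho_{k+1}$, we have $\tP_{k+1}=\Psi_{k+1}^*\ge s$. Since $1-\zeta(x)\le x$ for $x\ge0$, this gives
\begin{equation}\label{gain}
\mathrm I\ge\kappa s\int\rho_j-O(\vartheta)\ge\kappa s-\|\sigma\tP_j\|-O(\vartheta).
\end{equation}

In $\mathrm{II}$ we apply Lemma~\ref{flux}(ii) to $y=\rho_{k+1}\tP_{k+1}$, with $\xi=0$. Again $|Dy|+|Ty|$ is bounded by $\sigma$ times a small sequence. Hence, with a structural $C_1$,
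\begin{equation}\label{loss}
|\mathrm{II}|\le C_1sP(s)+O(\vartheta),\qquad P(s)\coloneqq\sum_{k\ge j}\int\fc_k\sigma^2\,\frac{\Psi_{k+1}^*}s\,1_{\{\Psi_{k+1}^*<2s\}} .
\end{equation}

\subsection*{Step 5: Choice of the parameters}
The functions $\Psi_k^*$ do not depend on $s$, and $\sum_i2^ix1_{\{2^ix<2\}}\le4$ for $x\ge0$. Proposition~\ref{carleson} therefore gives
\[
\sum_{i\ge2}P(2^{-i})\le4\sum_{k\ge j}\int\fc_k\sigma^2\lesssim1,
\]
uniformly in $\eta$, $j$ and $L$. Thus there is a structural $N$ such that $C_1P(s)\le\kappa/2$ for some $s\in\{2^{-2},\dots,2^{-N}\}$. For this $s$, the estimates \eqref{balance}--\eqref{loss} yield
\[
\kappa2^{-N-1}\le C\|\sigma\tP_j\|+C\eta+C_\eta\vartheta .
\]
We fix $\eta$ so small that $C\eta\le\kappa2^{-N-2}$. By \eqref{smallseq} and \eqref{mass},
\[
\|\sigma\tP_j\|\le\|\sigma\Psi(\Lambda)\|+C\vartheta+C_{j,\tau}L^{-1/2}.
\]
Choosing first $j$ and then $L$ large gives \eqref{goal}.
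\end{proof}

\section{A Hardy inequality with small constant}\label{hardy}

The inequality $\iint\phi^2/\lambda\lesssim\iint\lambda|\nabla\phi|^2$ is false in general, as functions varying slowly in $\log\lambda$ show. On the set where $q$ is small, a parabolic version holds with an arbitrarily small constant. We take $S=8$.

\begin{prop}\label{hardyprop}
For every $\delta>0$ there is $\varepsilon\in(0,1/2)$, depending only on $\delta$ and the structural constants, with the following property. Let $\phi\in\cV_S$ be bounded and non-negative, with $\cL(\phi^2)\in L^1$. If $\phi$ vanishes where $q>\varepsilon$ and where $\lambda>1$, then
\[
\iint\frac{\phi^2}\lambda\le\delta\iint\lambda\big(|\nabla\phi|^2+|\cL(\phi^2)|\big).
\]
\end{prop}

\begin{proof}
We have $\phi\le2\|\phi\|_\infty(1-q)$. Since $1-q\in\cV_S$ vanishes at $\lambda=0$, the left-hand side is finite. Let $\tau\in(0,1)$, and let $\varepsilon$ be given by Proposition~\ref{lower} for $\tau/2$. We shall prove that, for $k\ge1$,
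\begin{equation}\label{hardyk}
\iint_{J_k}\frac{\phi^2}\lambda\lesssim\tau\iint_{(\lambda_k/2,4\lambda_k)}\Big(\frac{\phi^2}\lambda+\lambda|\nabla\phi|^2+\lambda|\cL(\phi^2)|\Big)\eqqcolon\tau H .
\end{equation}
The proposition then follows by summing in $k$ and taking $\tau$ small. We rescale so that $\lambda_k=1$.

We first show that $\phi$ varies little in time. Let a bar denote the average $\overline f(t)\coloneqq\int_0^\infty e^{-h}f(t-\tau h)\dd h$, and put $\Omega\coloneqq\phi^2$. Then
\[
\Omega-\overline\Omega=\tau\partial_t\overline\Omega=\tau\big(\operatorname{div}_{\lambda,x}\overline{A\nabla\Omega}+\overline{\cL\Omega}\big).
\]
For $\iota>0$ let $\phi_1\coloneqq(\Omega+\iota)^{1/2}$ and $\phi_2\coloneqq(\overline\Omega+\iota)^{1/2}$. We test with $\varphi\,(\phi_1-\phi_2)/(\phi_1+\phi_2)$, where $\varphi\in C_0^\infty(1/2,4)$ is non-negative and equals $1$ on $[1,2]$. By the Cauchy--Schwarz inequality,
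\[
|\nabla\phi_2|^2\le\overline{|\nabla\phi|^2},\qquad|\overline{A\nabla\Omega}|^2\lesssim\phi_2^2\,\overline{|\nabla\phi|^2}.
\]
The quotient in the test function is bounded by $1$, and its gradient by $2(|\nabla\phi|+|\nabla\phi_2|)/(\phi_1+\phi_2)$. Hence $\iint\varphi(\phi_1-\phi_2)^2\lesssim\tau H$. Letting $\iota\to0$, we find for $\psi\coloneqq\overline\Omega^{\,1/2}$ that
\[
\iint_{[1,2]}(\phi-\psi)^2\lesssim\tau H .
\]
Moreover, at each height,
\[
\|\psi^h-\psi\|^2\le\int|\overline\Omega^{\,h}-\overline\Omega|\le2|h|\tau^{-1}\|\phi\|^2 .
\]
Let $\sigma$ be the convolution of $\phi$ in time with $(2\tau^2)^{-1}e^{-|t|/\tau^2}$. The last two displays give
\begin{equation}\label{close}
\iint_{[1,2]}(\phi-\sigma)^2\lesssim\tau H .
\end{equation}

For almost every $\Lambda\in[1,2]$, the function $\sigma=\sigma(\Lambda,\cdot)$ satisfies $\tau^2|\partial_t\sigma|\le\sigma$ and $\|\gradx\sigma\|\le\|\gradx\phi\|$. Either $\|\sigma\|<\tau\|\gradx\sigma\|$, or $\sigma$ is a test weight at scale $\tau$ and hence at scale $\tau\Lambda/2$. In the second case, Proposition~\ref{lower} and the support of $\phi$ give $s_0\|\sigma\|^2\le\|\sigma-\phi\|^2$. In both cases,
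\[
\|\phi\|^2\lesssim\|\phi-\sigma\|^2+\tau^2\|\gradx\phi\|^2
\]
at height $\Lambda$. Integrating in $\Lambda$ and using \eqref{close} proves \eqref{hardyk}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

By Section~\ref{solutions} and scaling, it suffices to treat $u=u^1$, which vanishes for $\lambda\ge1$. Let $\eta$ be a small structural constant, to be fixed in Section~\ref{energy}. Fix pairwise disjoint sets $E_k\subset Z$ of finite measure, all but finitely many of them empty. For a large integer $N$ define
\[
V\coloneqq\sum_{k=0}^N\lambda_k^{-2}\,1_{I_k}(\lambda)\,\big(g_k^2+1_{E_k}\big).
\]
By Proposition~\ref{carleson} and the disjointness of the sets $E_k$, this is a Carleson potential with a structural constant $C_0$. Let $q$ be its survival function on $(0,8)\times Z$.

\subsection{The subsolution}
For $M\ge1$ and $p\ge8M$ we put
\[
U\coloneqq|u|^pe^{Mq^2},\qquad\nu\coloneqq-\cL U .
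\]
Write $U=F(u,q)$. Both partial derivatives of $F$ vanish where $u=0$. Hence, if $\varphi$ is a bounded test function or a function in $C_0^\infty(0,8)$ of $\lambda$ alone, we may test the equations for $u$ and $q$ with $\varphi\,\partial_1F(u,q)$ and $\varphi\,\partial_2F(u,q)$. It follows that \eqref{ito} holds for $U$ in all of $(0,8)\times Z$, and that \eqref{one} holds. The functions $U$, $\nabla U$ and $\nu$ are integrable and vanish where $u=0$.

Where $u\ne0$, formula \eqref{ito} reads
\[
\frac\nu U=|\nabla\log U|_A^2-\frac1p\big|\nabla\log|u|^p\big|_A^2+2M|\nabla q|_A^2+2MVq^2 .
\]
Since $\nabla\log|u|^p=\nabla\log U-2Mq\nabla q$, we have
\begin{equation}\label{logu}
\big|\nabla\log|u|^p\big|_A^2\le2|\nabla\log U|_A^2+8M^2|\nabla q|_A^2 .
\end{equation}
As $p\ge8M$, we conclude that
\begin{equation}\label{dissipation}
\nu\ge\frac\kappa2\frac{|\nabla U|^2}U+\kappa M\big(|\nabla q|^2+Vq^2\big)U .
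\end{equation}
This is where $p$ has to be large.

\subsection{The energy inequality}\label{energy}
Let $\mathcal I\coloneqq\iint\lambda\nu<\infty$. We sum \eqref{greenid} over $0\le k\le l$ with $\rho=1$ and $\Phi=U$, and use \eqref{abel}. Since $U$ vanishes on $J_0$,
\[
\iint\nu\sum_{k=0}^lG_k=\int a_lU_{l+1}+\sum_{k=0}^{l-1}\int(a_k-a_{k+1})U_{k+1}-\sum_{k=0}^l\mathcal R_k .
\]
By \eqref{dissipation}, Lemma~\ref{increments}(i) applies with $Q\lesssim\nu$, and
\[
|\mathcal R_k|\le\eta^2\iint_{I_k}\lambda\nu+C_\eta\iint_{I_k}\frac{g_k^2U}\lambda .
\]
As $u$ is bounded and $u(\lambda)\to f$ in $L^2$, the same lemma gives
\[
\limsup_{l\to\infty}\Big|\int a_lU_{l+1}\Big|\lesssim e^M\|f\|_p^p .
\]
With \eqref{positive}, we obtain
\[
\frac{\mathcal I}2\le Ce^M\|f\|_p^p+C\eta^2\mathcal I+C_\eta\sum_{k\ge0}\iint_{I_k}\frac{g_k^2U}\lambda .
\]
The constant in front of $\eta^2$ is independent of $V$, $M$ and $p$, and we fix $\eta$ so that $C\eta^2\le1/4$. By \eqref{finite}, the terms with $k>N$ contribute at most $Ce^M\|f\|_\infty^p\sum_{k>N}\|g_k\|^2$, which is $o(1)$ as $N\to\infty$. Therefore, with a structural $C_2$,
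\begin{equation}\label{star}
\mathcal I\le C_2e^M\|f\|_p^p+C_2\iint\lambda VU+o(1).
\end{equation}

\subsection{Absorbing the potential}
Let $\delta>0$ and take $\varepsilon$ from Proposition~\ref{hardyprop}. The function
\[
\phi\coloneqq\zeta(2q/\varepsilon)\sqrt U
\]
satisfies the hypotheses of that proposition. The derivatives of $\zeta(2q/\varepsilon)$ are supported where $q\ge\varepsilon/2$, so \eqref{ito} and \eqref{dissipation} give
\[
|\nabla\phi|^2+|\cL(\phi^2)|\le C\nu+C_\varepsilon\big(|\nabla q|^2+Vq^2\big)U\le\Big(C+\frac{C_\varepsilon}M\Big)\nu .
\]
Where $q\le\varepsilon/2$, we have $\lambda VU\le C_0\phi^2/\lambda$. Elsewhere, $VU\le4\varepsilon^{-2}Vq^2U\le C_\varepsilon\nu/M$. For $\delta\le1$, Proposition~\ref{hardyprop} now yields
\[
\iint\lambda VU\le\Big(C\delta+\frac{C_\varepsilon}M\Big)\mathcal I .
\]
We choose $\delta$, which determines $\varepsilon$, and then $M$, so that the factor on the right is at most $1/(2C_2)$. These choices are structural. We set $p_0\coloneqq8M$ and deduce from \eqref{star} that
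\begin{equation}\label{absorbed}
\mathcal I+\iint\lambda VU\lesssim\|f\|_p^p+o(1).
\end{equation}

\subsection{Conclusion}
By \eqref{logu} and \eqref{dissipation}, $|\nabla|u|^{p/2}|^2\lesssim\nu$. Also $|u|^p\le U$. Letting $N\to\infty$ in \eqref{absorbed}, we get
\[
\iint\lambda\big|\nabla|u|^{p/2}\big|^2+\sum_{k\ge0}\int_{E_k}\frac1{\lambda_k}\int_{J_k}|u|^p\dd\lambda\dd\mu\lesssim\|f\|_p^p .
\]
The disjoint sets $E_k$ were arbitrary. Taking the supremum over them gives
\[
\int_Z\sup_{k\ge0}\frac1{\lambda_k}\int_{J_k}|u|^p\dd\lambda\dd\mu\lesssim\|f\|_p^p .
\]
Finally, the fundamental theorem of calculus applied to $|u|^{p/2}$ shows that
\[
\sup_{\lambda\in J_k}|u|^p\le\frac2{\lambda_k}\int_{J_k}|u|^p\dd\lambda+2\int_{J_k}\lambda\big|\partial_\lambda|u|^{p/2}\big|^2\dd\lambda .
\]
The last three displays prove \eqref{mainest}. \qed

\section{Proofs of the corollaries}\label{applications}

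\begin{proof}[Proof of Corollary \ref{symmetric}]
The operator $\cH_0\coloneqq-\divx B\gradx$ is self-adjoint and non-negative in $L^2(m)$. The Fourier transform in time turns $\cH$ into the normal operator $\mathrm i\tau+\cH_0$. By the spectral theorem,
\[
\|\sqrt{\cH}\,v\|^2=\|\sqrt{\cH^*}\,v\|^2\ge\|\sqrt{\cH_0}\,v\|^2\ge\kappa\|\gradx v\|^2 .
\]
Thus Theorem~\ref{main} applies with $K=\kappa^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weighted}]
Here constants may depend on $n$, $\kappa$ and $[w]_{A_2}$. We take $X=\R^n$ and $\mathrm dm=w\dd x$, and let $H^1$ be the weighted Sobolev space, so that $\divx=w^{-1}\operatorname{div}w$.

The operator $\cH$ extends the maximal accretive operator constructed in \cite{AtEN}, and so the two coincide. By \cite[Thm.~1.1]{AtEN},
\[
\|\sqrt\cH\,v\|\sim\|\gradx v\|+\|D_t^{1/2}v\| .
\]
Time reversal gives the same for $\cH^*$. Hence \eqref{kato} holds, and Theorem~\ref{main} applies to all $f\in C_0^\infty(\R^{n+1})\subset\cD$.

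Regarded as a function of $(\lambda,x)$, the weight $w$ is again in $A_2$. Weak solutions are therefore continuous and satisfy Moser's estimate
\begin{equation}\label{moser}
|u(\lambda,z)|^2\le\frac C{\lambda\,\mu(\Delta_\lambda(z))}\int_{\lambda/2}^{2\lambda}\int_{\Delta_\lambda(z)}|u|^2\dd\mu\dd\lambda',
\end{equation}
see \cite{CS,Ishige} and \cite[Thm.~1.1]{Baadi}. Let $\mathcal M$ be the maximal operator over the sets $\Delta_r(z)$ with respect to the doubling measure $\mu$. By \eqref{moser},
\[
(N_*u)^2\le C\mathcal M\big(\sup_\lambda|u|^2\big).
\]
As $p\ge p_0\ge8$, Theorem~\ref{main} yields $\|N_*u\|_p\le C\|f\|_p$.

Next, $v_h\coloneqq\sup_{\lambda<h}|u(\lambda)-f|$ decreases to $0$ in $L^2(\mu)$ as $h\to0$, because $\partial_\lambda u\in L^2$. Hence $\mathcal M(v_h^2)\to0$ almost everywhere. Applying \eqref{moser} to the solution $u-f(z)$ shows that $u\to f(z)$ non-tangentially at almost every $z$.

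For general $f\in L^p(\mu)$ we approximate by test functions. The solutions converge locally uniformly, and their limit is a weak solution by Caccioppoli's inequality. The maximal estimate and the convergence almost everywhere pass to the limit in the usual way.

Finally, parabolic measure with pole $(\lambda,z)$ is the measure that represents the positive functional $f\mapsto u(\lambda,z)$ on test functions. Since
\[
|u(\lambda,z)|\le\inf_{\Delta_\lambda(z)}N_*u\le C\mu(\Delta_\lambda(z))^{-1/p}\|f\|_p,
\]
it has a density in $L^{p'}(\mu)$ with the stated bound.
\end{proof}

\end{document}
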